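\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\La}{\Lambda}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Sampling lattices for the bivariate Gaussian]{A characterization of the sampling lattices and lattice Gabor frames of the bivariate Gaussian function}
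\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study sampling in the space spanned by the integer shifts of a bivariate Gaussian. For every planar lattice we find the exact scale at which stable reconstruction breaks down. It is determined by the volume of the lattice and by the solutions of an equation of Pell type.

For the non-uniform slanted configurations of Romero, Ulanovskii and Zlotnikov we enlarge the range of densities that guarantee sampling, prove that a part of the new range is optimal, and show that densities alone do not determine the sampling property.

The results on lattices follow from a characterization of all lattices in $\R^4$ that generate a Gabor frame with a Gaussian window. In particular, a transcendental lattice generates a frame if and only if its volume is less than $1$. The threshold known before, and conjectured to be sharp, was $1/2$.
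\end{abstract}
\maketitle

\section{Introduction}
\subsection{Sampling sets}
Let $a>0$ and $g_a(x)=e^{-a|x|^2}$, $x\in\R^2$. This article is about the shift-invariant space
\[
V^2_a(\R^2)=\Big\{\sum_{m\in\Z^2}c_m\,g_a(\cdot-m):c\in\ell^2(\Z^2)\Big\}.
\]
The spaces $V^1_a(\R^2)$ and $V^\infty_a(\R^2)$ are defined likewise. A separated set $\La\subset\R^2$ is a \emph{sampling set} if there are $A,B>0$ with
\[
A\|f\|_2^2\le\sum_{\lambda\in\La}|f(\lambda)|^2\le B\|f\|_2^2,\qquad f\in V^2_a(\R^2).
\]
In one variable the lower Beurling density $D^-$ decides the matter outside the critical case: $D^->1$ is sufficient and $D^-\ge1$ is necessary \cite{grs}. In two variables $D^-\ge1$ is still necessary, but no density is large enough to be sufficient.

Romero, Ulanovskii and Zlotnikov \cite{ruz} studied the following \emph{slanted configurations}. Let $p,q$ be coprime integers and $n=p^2+q^2$. For separated sets $X,Y\subset\R$ put
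\begin{equation}\label{slanted}
\begin{gathered}
\La(X,Y)=\{x\,(p,q)+y\,(-q,p):x\in X,\ y\in Y\},\\
d_1=D^-(X),\qquad d_2=D^-(Y).
\end{gathered}
\end{equation}
In their notation $\sigma^2=n$, $\Gamma_1=nX$ and $\Gamma_2=Y$.

\begin{theorem}[{\cite[Theorem 1.2]{ruz}}]\label{th_ruz}
If $\min(d_1,d_2)>1$ and $\max(d_1,d_2)>n$, then $\La(X,Y)$ is a sampling set. If $\La(X,Y)$ is a sampling set, then $\min(d_1,d_2)\ge1$ and $d_1d_2\ge n$.
\end{theorem}

There is a wide gap between the two conditions, even when $X$ and $Y$ are arithmetic progressions. Our first result determines the sampling threshold of every lattice in the plane, whether or not it has the form \eqref{slanted}.

We write $|\La|$ for the volume of a lattice $\La$ and $\|S\|$ for the operator norm of a matrix. A \emph{Pell pair} for $\La\subset\R^2$ consists of an integer $r\ge1$ and a real symmetric positive semidefinite matrix $S\ne0$ such that
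\begin{equation}\label{pell}
S\La\subset\Z^2\qquad\text{and}\qquad|\La|\det S=r(r-1).
\end{equation}
The name refers to the form $(2r-1)^2-4|\La|\det S=1$ of the last equation. Set
\begin{equation}\label{rho}
\rho(\La)=\min\Big(\big\{|\La|^{-1/2}\big\}\cup\big\{\|S\|/r:(r,S)\text{ is a Pell pair for }\La\big\}\Big).
\end{equation}
The minimum exists. Indeed, $\|S\|/r\le\rho_0<|\La|^{-1/2}$ implies $1-1/r\le\rho_0^2|\La|<1$, and this leaves finitely many pairs.

\begin{theorem}\label{th_lat}
Let $a>0$ and let $\La\subset\R^2$ be a lattice.
\begin{itemize}
\item[(a)] All translates of $\La$ are sampling sets for $V^2_a(\R^2)$ if and only if $\rho(\La)>1$.
\item[(b)] If $\rho(\La)<1$, then no translate of $\La$ is a sampling set for $V^2_a(\R^2)$.
\end{itemize}
\end{theorem}

Since $\rho(t\La)=\rho(\La)/t$, the number $\rho$ plays the role that the density plays in one variable. For $\rho(\La)=1$ the answer can depend on the translate, as it does for $\Z^2$. The criterion does not involve $a$, and only $r\le(1-|\La|)^{-1}$ has to be examined. If $\La=A\Z^2$ and the entries of $A$ are linearly independent over $\Q$, then $MA^{-1}$ is not symmetric for any integer matrix $M\neq0$. In that case there are no Pell pairs, and the criterion is just $|\La|<1$.

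\subsection{Slanted configurations}
For lattices of the form \eqref{slanted} the relevant condition is the existence of integers $r\ge1$ and $k,l\ge0$, with $(k,l)\ne(0,0)$, such that
\begin{equation}\label{stair}
nkl=r(r-1),\qquad kd_1\le r,\qquad ld_2\le r.
\end{equation}

\begin{corollary}\label{co_slant}
Let $d_1,d_2>0$ and $\La=\La(d_1^{-1}\Z,d_2^{-1}\Z)$.
\begin{itemize}
\item[(a)] If $d_1d_2\le n$, or if \eqref{stair} has a solution, then some translate of $\La$ is not a sampling set.
\item[(b)] If $d_1d_2>n$, \eqref{stair} has no solution, and $d_1/d_2\notin\Q$, then all translates of $\La$ are sampling sets.
\item[(c)] For $(p,q)=(6,1)$ and $(d_1,d_2)=(7.65,\,5.1)$ no translate of $\La$ is a sampling set. Yet there is a configuration \eqref{slanted} with the same $p,q,d_1,d_2$ all of whose translates are sampling sets.
\end{itemize}
\end{corollary}

Taking $(k,l,r)=(1,n-1,n)$, we see that the necessary conditions of Theorem~\ref{th_ruz} are not sufficient for any $n\ge2$, even with strict inequalities. (For $n=2$ compare \cite{pr}.) By part (c), no condition on $d_1,d_2$ can be both necessary and sufficient in general. One may still ask which densities force the sampling property for arbitrary $X$ and $Y$. The next theorem extends the range of Theorem~\ref{th_ruz}, which corresponds to $m=1$ and $m=n$ below.

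\begin{theorem}\label{th_nonuni}
Let $n=p^2+q^2\ge2$.
\begin{itemize}
\item[(a)] Let $X,Y\subset\R$ be separated. Then $\La(X,Y)$ is a sampling set for $V^2_a(\R^2)$ if
\begin{equation}\label{cond1}
d_1>m\quad\text{and}\quad d_2>n+1-m\quad\text{for some }m\in\{1,\dots,n\},
\end{equation}
or if
\begin{equation}\label{cond2}
\max(d_1,d_2)>n-1\quad\text{and}\quad\min(d_1,d_2)>\frac n{n-1}.
\end{equation}
\item[(b)] Suppose that $d_1,d_2>0$ satisfy neither \eqref{cond1} nor \eqref{cond2}, and that $(n-2)\min(d_1,d_2)\le n-1$. Then there are arithmetic progressions $X,Y$ of densities $d_1,d_2$ for which $\La(X,Y)$ is not a sampling set.
\end{itemize}
\end{theorem}

The corners of the region \eqref{cond2} lie on the critical curve $d_1d_2=n$. For $n=2$ part (b) covers all densities. For $n>2$ and $\min(d_1,d_2)>\frac{n-1}{n-2}$ we do not know exactly which densities force sampling for all non-uniform $X,Y$.

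\subsection{Gabor frames}
We identify $(t,\omega)\in\R^2\times\R^2$ with $t+i\omega\in\Cc^2$ and write $\langle z,w\rangle=z_1\bar w_1+z_2\bar w_2$. The Gabor system of $g$ along $\Delta\subset\Cc^2$ is
\[
\cG(g,\Delta)=\{e^{2\pi i\,\omega\cdot x}g(x-t):t+i\omega\in\Delta\}.
\]
In one variable, a lattice generates a frame with the Gaussian window exactly when its volume is less than $1$ \cite{ly,sw}. In two variables this condition is necessary but not sufficient. Frames have been constructed on certain complex lattices \cite{g11} and on certain lattices $\La\times\Z^2$ \cite{pr,ruz}, and there are counterexamples in \cite{gl,pr}. Luef and Wang \cite{lw} proved that $|\Delta|<1/2$ is sufficient if $\Delta$ is \emph{transcendental}. This means that the torus $\Cc^2/\Delta^\circ$ contains no compact complex curve, where $\Delta^\circ=\{z:\im\langle z,\Delta\rangle\subset\Z\}$ is the adjoint lattice. Almost every lattice has this property; see also \cite{ltw}. More recently, de Dios Pont, Liehr and Taylor \cite{dlt} found lattices of volume less than $1$ that admit no Schwartz window at all, and Caragea and Pfander \cite{cp} classified the lattices that admit one.

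We determine the frame set of the Gaussian. Call a Hermitian $2\times2$ matrix $H$ \emph{integral on $\Delta$} if $\im\langle H\gamma,\gamma'\rangle\in\Z$ for all $\gamma,\gamma'\in\Delta$. Inequalities between Hermitian matrices are meant in the sense of quadratic forms.

\begin{theorem}\label{th_gabor}
Let $\Delta\subset\Cc^2$ be a lattice. Then $\cG(g_\pi,\Delta)$ is a frame of $L^2(\R^2)$ if and only if $|\Delta|<1$ and there is no Hermitian matrix $H\neq0$, integral on $\Delta$, such that
\begin{equation}\label{obstr}
0\le H\le rI\quad\text{and}\quad|\Delta|\det H=r(r-1)\quad\text{for some integer }r\ge1.
\end{equation}
\end{theorem}

Anisotropic and chirped Gaussians reduce to $g_\pi$ by a symplectic change of the lattice, so the theorem covers them as well.

\begin{corollary}\label{co_trans}
A transcendental lattice $\Delta\subset\Cc^2$ generates a Gabor frame with window $g_\pi$ if and only if $|\Delta|<1$.
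\end{corollary}

In dimension two this answers Problem A of \cite{lw}. It also disproves Conjecture A of that paper, which predicts the threshold $1/2$.

The equation in \eqref{obstr} is known in algebraic geometry. Rojas \cite{ro}, building on \cite{lr}, used Bridgeland stability to show that it governs the basepoint-freeness threshold of abelian surfaces of Picard number one. Ito \cite{ito} completed that computation by means of \cite{ap} and extended it to certain other polarized abelian surfaces; see also \cite{yy}. Those results concern algebraic tori and rational multiples of a polarization, and Rojas's theorem suggested the form of our criterion. The necessity of the criterion comes from a Chern class argument, as in \cite{dlt}.

The main work lies in the sufficiency, where the torus $\Cc^2/\Delta$ need not be algebraic and the Gaussian weight need not come from a bundle on it. As in Reider's method \cite{re}, we form extensions of bundles and apply Bogomolov's inequality. Our extensions live on $\Cc^2$ and form an infinite-dimensional family. The key point is that Gaussian decay forces the relevant part of them to have finite rank, so that it descends to a vector bundle on the torus.

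\subsection{Organization}
Section~\ref{sec_pre} collects the known results that we use. Sections~\ref{sec_uniq} and~\ref{sec_non} treat uniqueness and non-uniqueness for entire functions on lattices in $\Cc^2$. Theorems~\ref{th_gabor} and~\ref{th_lat} and their corollaries are derived in Section~\ref{sec_main}, and Theorem~\ref{th_nonuni} in Section~\ref{sec_nonuni}. Two analytic lemmas are proved in Section~\ref{sec_post}.

\section{Preliminaries}\label{sec_pre}
We write $f\lesssim g$ if $f\le Cg$ for some constant $C$.

\subsection{Sampling, uniqueness and frames}
Parts (a) and (b) below are the bivariate forms of \cite[Theorems 3.1 and 2.3]{grs}, stated in \cite[Propositions 2.1 and 7.1]{ruz}. Weak convergence of sets means local convergence in the Hausdorff sense. Part (c) is the criterion of \cite{g07} after the Bargmann transform; see \cite[Proposition 2.1]{ltw}. Part (d) is the Balian--Low theorem of \cite{afk}.

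\begin{proposition}\label{pr_known}
Let $\La\subset\R^2$ be separated and let $\Delta\subset\Cc^2$ be a lattice.
\begin{itemize}
\item[(a)] $\La$ is a sampling set if and only if no non-zero $f\in V^\infty_a(\R^2)$ vanishes on a weak limit of integer translates of $\La$.
\item[(b)] All translates of $\La$ are sampling sets if and only if $\cG(g_a,-\La+i\Z^2)$ is a frame.
\item[(c)] $\cG(g_\pi,\Delta)$ is a frame if and only if no entire function $F\ne0$ with $|F(z)|\lesssim e^{\pi|z|^2/2}$ vanishes on $\Delta$.
\item[(d)] If $\cG(g_\pi,\Delta)$ is a frame, then $|\Delta|<1$.
\end{itemize}
\end{proposition}

\subsection{Bundles on a complex torus}
Let $T=\Cc^2/\Delta$ and let $Q$ be a closed fundamental parallelepiped of $\Delta$. A \emph{bundle} is a holomorphic vector bundle on $T$ with a smooth Hermitian metric. We use the following standard facts.

\smallskip
\noindent{\bf (F1)} \cite[Chapters 2 and 3]{bl}. The first Chern classes of line bundles on $T$ are identified with the Hermitian matrices that are integral on $\Delta$. If $c_1(M)=H$, then $c_1(M)^2=2|\Delta|\det H$. The pull-back of $M$ to $\Cc^2$ has a trivialization in which $|f(z)|e^{-\pi\langle Hz,z\rangle/2}$ defines a metric on $M$. If $H>0$, then $\dim H^0(T,M)=|\Delta|\det H$, which is the Pfaffian of $\im\langle H\cdot,\cdot\rangle$ on $\Delta$.

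\smallskip
\noindent{\bf (F2)} \cite[Chapter V]{ko}. The double dual of a torsion-free coherent sheaf on $T$ is locally free, and agrees with the sheaf outside a finite set. The kernel of a morphism of bundles is locally free. The rank, $c_1$ and $\ch_2$ are additive in exact sequences, and $\ch_2$ is an integer by the Riemann--Roch theorem.

\smallskip
\noindent{\bf (F3)} \cite[Chapters IV and V]{ko}, \cite{uy}. Let $|\Delta|=1$. The slope of a sheaf for the Euclidean K\"ahler form is $\tr c_1/\rk$. Every bundle has a filtration whose successive quotients $E_1,\dots,E_N$ are torsion-free and stable, with non-increasing slopes; here $E_1$ is a subsheaf and $E_N$ is a quotient of the bundle. Each $E_i$ satisfies Bogomolov's inequality
\[
\rk(E_i)\,\ch_2(E_i)\le\det c_1(E_i).
\]

From now on, a \emph{section} of $E$ means a section of the pull-back of $E$ to $\Cc^2$, unless stated otherwise. For a section or an $E$-valued form $f$, and for $s\in\R$ and $\gamma\in\Delta$, put
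\[
|f(z)|_s=|f(z)|\,e^{-\pi s|z|^2/2},\qquad
\tau_{s,\gamma}f(z)=e^{\pi s(\langle z,\gamma\rangle-|\gamma|^2/2)}f(z-\gamma).
\]
The operators $\tau_{s,\gamma}$ commute with $\dbar$, and
\begin{equation}\label{cocycle}
|\tau_{s,\gamma}f(z)|_s=|f(z-\gamma)|_s,\qquad
\tau_{s,\gamma}\tau_{s,\gamma'}=e^{\pi is\im\langle\gamma',\gamma\rangle}\tau_{s,\gamma+\gamma'}.
\end{equation}
Let $\mathcal H^j_s(E)$ be the space of $E$-valued $(0,j)$-forms on $\Cc^2$ that are square integrable and harmonic for the metric $|\cdot|_s$. Its von Neumann dimension $h^j_s(E)$ is the integral over $Q$ of $\sum_\nu|e_\nu|_s^2$, where $(e_\nu)$ is an orthonormal basis. It is positive unless the space is zero. We need Atiyah's $L^2$-index theorem in Gromov's version for projective actions \cite[Section 2.3]{gro}; see also \cite[Chapter 8]{ba} and \cite{wa}.

\begin{proposition}\label{pr_index}
If $|\Delta|=1$, then for every bundle $E$ and every $s\in\R$,
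\[
h^0_s(E)-h^1_s(E)+h^2_s(E)=s^2\rk E+s\tr c_1(E)+\ch_2(E).
\]
\end{proposition}

\section{Uniqueness along lattices}\label{sec_uniq}
The following theorem is the core of the article.

\begin{theorem}\label{th_uniq}
Let $|\Delta|=1$ and $0<\alpha<1$. Suppose that an entire function $F\ne0$ with $|F(z)|\lesssim e^{\pi\alpha|z|^2/2}$ vanishes on $\Delta$. Then there are an integer $r\ge1$ and a Hermitian matrix $H\ne0$, integral on $\Delta$, such that $0\le H\le r\alpha I$ and $\det H=r(r-1)$.
\end{theorem}

The lattice $\Delta$ and the number $\alpha$ are fixed throughout this section.

\subsection{Admissible bundles}
Let $\cF_s(E)$ be the Banach space of holomorphic sections of $E$ with
\[
\|f\|=\sup_{z\in\Cc^2}|f(z)|_s\,e^{-|z|}<\infty.
\]
The operator $\tau_{s,\gamma}$ acts on it with norm at most $e^{|\gamma|}$. We say that $E$ is \emph{$s$-generated} if $\cF_s(E)$ spans the fibre of $E$ at some point, and hence at all points of a dense open set.

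\begin{lemma}\label{le_pos}
\begin{itemize}
\item[(a)] If $E$ is $s$-generated, then every torsion-free quotient of $E$ of rank $j$ has $c_1\ge-jsI$.
\item[(b)] If $E^*$ is $s$-generated, then every coherent subsheaf of $E$ of rank $j$ has $c_1\le jsI$.
\end{itemize}
\end{lemma}
\begin{proof}
In (a), let $M$ be the determinant bundle of the quotient. There is a non-zero morphism $\bigwedge^jE\to M$, so a suitable product of $j$ elements of $\cF_s(E)$ gives a non-zero section of $M$. By (F1), it is an entire function bounded by a multiple of
\[
\exp\big(\tfrac\pi2\langle(c_1(M)+jsI)z,z\rangle+j|z|\big).
\]
If the Hermitian form were negative on a complex line, this function would vanish on every parallel line by Liouville's theorem. This proves (a). For a subsheaf $\cS$ as in (b), apply the same argument to $\bigwedge^jE^*\to(\det\cS)^*$.
\end{proof}

Call a non-zero bundle $E$ \emph{admissible} if it is $\alpha$-generated and
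\begin{equation}\label{adm}
c_1(\cS)\le-(\rk\cS-1)I\qquad\text{for every coherent subsheaf }0\ne\cS\subset E.
\end{equation}
The trivial line bundle $\cO$ is admissible. If $E$ is admissible, $r=\rk E$ and $H=-c_1(E)$, then \eqref{adm} and Lemma~\ref{le_pos} give
\begin{equation}\label{squeeze}
(r-1)I\le H\le r\alpha I.
\end{equation}
Thus $r\le(1-\alpha)^{-1}$, and only finitely many pairs $(r,H)$ occur. We call $(r,\tr H)$ the \emph{size} of $E$ and order sizes lexicographically. The matrix in Theorem~\ref{th_uniq} will come from an admissible bundle of maximal size.

\subsection{Enlarging an admissible bundle}
Let $\Sigma$ be either $\emptyset$ or $\Delta$. Put $w_\emptyset=1$ and $w_\Delta(z)=1+\dist(z,\Delta)^{-3}$; both are locally integrable. Derivatives are taken in the sense of distributions. Recall that a continuous $\dbar$-closed $(0,1)$-form has continuous local primitives, by Dolbeault's lemma and elliptic regularity. The next lemma is a form of the Hartogs phenomenon. It is proved in Section~\ref{sec_post}.

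\begin{lemma}\label{le_dbar}
Let $\varepsilon>0$. Let $\theta$ be a locally integrable $\dbar$-closed $(0,1)$-form on $\Cc^2$, continuous off $\Sigma$, with $|\theta(z)|\le w_\Sigma(z)e^{-2\varepsilon|z|^2}$. Then $\dbar u=\theta$ has a unique locally integrable solution that is continuous off $\Sigma$ and satisfies, for every $\delta>0$,
\[
|u(z)|\le C_\delta\,e^{-\varepsilon|z|^2}\qquad\text{whenever }\dist(z,\Sigma)\ge\delta.
\]
The constants $C_\delta$ can be chosen independently of $\theta$.
\end{lemma}

We also need to pass from pointwise to global bounds.

\begin{lemma}\label{le_transfer}
Let $\mathcal B$ be a Banach space with operators $\tau_\gamma$, $\gamma\in\Delta$. Let $A$ be a linear map from $\mathcal B$ to the continuous sections of a bundle, with $A\tau_\gamma=\tau_{s,\gamma}A$. Suppose that $f\mapsto Af(z)$ is continuous for all $z$ in a dense set. Then
\[
\sup_{\gamma+Q}|Af|_s\lesssim\|\tau_{-\gamma}f\|,\qquad f\in\mathcal B,\ \gamma\in\Delta.
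\]
\end{lemma}
\begin{proof}
The closed graph theorem gives the case $\gamma=0$. Apply this case to $\tau_{-\gamma}f$ and use \eqref{cocycle}.
\end{proof}

Let $\cW(E,\Sigma)$ be the space of those $f\in\cF_\alpha(E)$ that vanish on $\Sigma$. Let $\cC(E,\Sigma)$ be the Banach space of continuous, $\dbar$-closed, $E^*$-valued $(0,1)$-forms $\eta$ on $\Cc^2\setminus\Sigma$ with
\[
\|\eta\|=\sup_{z\notin\Sigma}\frac{|\eta(z)|_{-1}\,e^{-|z|}}{w_\Sigma(z)}<\infty.
\]
The operators $\tau_{\alpha,\gamma}$ and $\tau_{-1,\gamma}$, respectively, act bijectively on these spaces, with norm at most $e^{|\gamma|}$.

\begin{proposition}\label{pr_enlarge}
Let $E$ be admissible, and suppose that $\cW(E,\Sigma)$ spans some fibre of $E$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There is an admissible bundle of larger size than $E$.
\item[(ii)] Every $\eta\in\cC(E,\Sigma)$ equals $\dbar v$ for a continuous section $v$ of $E^*$ on $\Cc^2\setminus\Sigma$. If $\Sigma=\emptyset$, one can choose $v$ so that
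\begin{equation}\label{vbound}
\sup_{\gamma+Q}|v|_{-1}\lesssim\sup_{z\in\Cc^2}|\eta(z)|_{-1}\,e^{-|z-\gamma|},\qquad\gamma\in\Delta.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
Write $r=\rk E$, $\cW=\cW(E,\Sigma)$, $\cC=\cC(E,\Sigma)$ and $\varepsilon=(1-\alpha)/2$.

\smallskip
\noindent{\bf Step 1} (primitives). For $f\in\cW$ and $\eta\in\cC$, the scalar form $\eta(f)$ satisfies
\[
|\eta(f)(z)|\lesssim\|f\|\,\|\eta\|\,w_\Sigma(z)\,e^{-2\varepsilon|z|^2}.
\]
It is closed off $\Sigma$. Near $\gamma\in\Sigma$ it is $O(|z-\gamma|^{-2})$, because $f(\gamma)=0$. Cutting it off at distance $\delta$ from $\gamma$ produces an error $O(\delta)$ in its derivative, so it is closed on all of $\Cc^2$. Let $u(f,\eta)$ be its primitive from Lemma~\ref{le_dbar}. By uniqueness, $u$ is bilinear and
\begin{equation}\label{equiv}
u(\tau_{\alpha,\gamma}f,\tau_{-1,\gamma}\eta)=\tau_{\alpha-1,\gamma}\,u(f,\eta).
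\end{equation}
For each $z\notin\Sigma$, the bilinear form $(f,\eta)\mapsto u(f,\eta)(z)$ is bounded.

\smallskip
\noindent{\bf Step 2} (finite rank). Let $k\ge0$, $\eta_1,\dots,\eta_k\in\cC$ and $f_1,\dots,f_{r+k}\in\cW$. Denote by $D(f_1,\dots,f_{r+k})$ the determinant of the $r+k$ vectors
\begin{equation}\label{columns}
\big(f_i,\,u(f_i,\eta_1),\dots,u(f_i,\eta_k)\big)\in E\oplus\Cc^k.
\end{equation}
It is a section of $\det E$ on $\Cc^2\setminus\Sigma$. Locally $\eta_j=\dbar v_j$, and row operations replace $u(f_i,\eta_j)$ by the holomorphic function $u(f_i,\eta_j)-v_j(f_i)$. So the determinant is holomorphic, and it extends across $\Sigma$ by Hartogs's theorem. Outside small disjoint balls of a fixed radius around the points of $\Sigma$ we have
\[
|D(f_1,\dots,f_{r+k})(z)|\lesssim\exp\big(\tfrac\pi2r\alpha|z|^2+r|z|-k\varepsilon|z|^2\big).
\]
By (F1), the maximum principle and Liouville's theorem, all these determinants vanish identically once $k$ is large enough. For $k=0$ one of them is non-zero, by hypothesis.

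Fix the largest $k$ for which some determinant is non-zero. Fix also $\eta_j$ and $f_i$ with $D:=D(f_1,\dots,f_{r+k})\not\equiv0$. The set $U=\{z\notin\Sigma:D(z)\ne0\}$ is open and dense.

\smallskip
\noindent{\bf Step 3} (a new bundle). On $\Cc^2$ consider the sheaf $\cO\otimes_\Cc\cW$, whose germs are finite sums $\sum h_\nu\otimes g_\nu$ with $h_\nu$ holomorphic and $g_\nu\in\cW$. Let $\mathcal R$ be the subsheaf defined by the relations
\begin{equation}\label{relations}
\sum h_\nu g_\nu=0,\qquad\sum h_\nu\,u(g_\nu,\eta)=0\ \text{ off $\Sigma$, for all }\eta\in\cC,
\end{equation}
and let $\cE=(\cO\otimes\cW)/\mathcal R$.

We claim that $\cE$ is coherent and torsion-free of rank $r+k$. Define an $\cO$-linear map
\[
\Phi:\cO\otimes\cW\to(\det E)^{\oplus(r+k)},\qquad
\Phi(1\otimes g)_i=D(f_1,\dots,f_{i-1},g,f_{i+1},\dots,f_{r+k}).
\]
Clearly $\mathcal R\subset\ker\Phi$. Conversely, let $\sum h_\nu\otimes g_\nu\in\ker\Phi$. By Cramer's rule on $U$, the first relation in \eqref{relations} holds, and the second holds for $\eta_1,\dots,\eta_k$. Let $\eta\in\cC$ be arbitrary. By the maximality of $k$, the determinant formed from $\eta_1,\dots,\eta_k,\eta$ and $f_1,\dots,f_{r+k},g_\nu$ vanishes. Multiplying by $h_\nu$ and summing, we get $D\sum h_\nu u(g_\nu,\eta)=0$. Hence $\mathcal R=\ker\Phi$.

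Thus $\cE$ is isomorphic to the image of $\Phi$. This is a subsheaf of a locally free sheaf, and it is generated by global sections. It is therefore coherent, by the Noether property of coherent analytic sheaves \cite[Chapter 5, \S6]{gr}. Write $\tilde g$ for the class of $1\otimes g$. On $U$ the sections $\tilde f_1,\dots,\tilde f_{r+k}$ form a basis of $\cE$. The claim follows.

The maps $h\otimes g\mapsto\tau_{-\alpha,\gamma}h\otimes\tau_{\alpha,\gamma}g$ define an action of $\Delta$ on $\cO\otimes\cW$ that covers the translations, because the two phase factors in \eqref{cocycle} cancel. By \eqref{equiv}, the action preserves $\mathcal R$. So $\cE$ descends to $T$. Let $E'$ be its double dual, which is a bundle of rank $r+k$. The map $\sum h_\nu\otimes g_\nu\mapsto\sum h_\nu g_\nu$ is equivariant, and induces a morphism $\psi:E'\to E$ on $T$. By construction, the map $g\mapsto\tilde g$ commutes with $\tau_{\alpha,\gamma}$.

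For $\eta\in\cC$, the formula $u_\eta(\sum h_\nu\tilde g_\nu)=\sum h_\nu u(g_\nu,\eta)$ defines a continuous section $u_\eta$ of $(E')^*$ off a discrete set, and
\begin{equation}\label{ueta}
\dbar u_\eta=\eta\circ\psi.
\end{equation}
Subtracting a local primitive of $\eta\circ\psi$ and applying Hartogs's theorem, we extend $u_\eta$ continuously to $\Cc^2\setminus\Sigma$, with \eqref{ueta} still valid. By \eqref{equiv}, the map $\eta\mapsto u_\eta$ commutes with $\tau_{-1,\gamma}$.

For $z\in U$, the map
\begin{equation}\label{iso}
(\psi,u_{\eta_1},\dots,u_{\eta_k}):E'_z\to E_z\oplus\Cc^k
\end{equation}
is an isomorphism, since it sends the basis $\tilde f_i(z)$ to the vectors \eqref{columns}. By Step 1 it follows that, for $z\in U$, the vector $\tilde g(z)$ depends continuously on $g\in\cW$, and $u_\eta(z)$ depends continuously on $\eta\in\cC$.

\smallskip
\noindent{\bf Step 4} ($E'$ is admissible). Lemma~\ref{le_transfer}, applied to $g\mapsto\tilde g$, shows that $\tilde g\in\cF_\alpha(E')$. Hence $E'$ is $\alpha$-generated.

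The kernel $K$ of $\psi$ is a bundle of rank $k$. By \eqref{ueta}, the restriction $u_\eta|_K$ is holomorphic off $\Sigma$, so it extends to a holomorphic section of $K^*$. By Lemma~\ref{le_transfer} it lies in $\cF_{-1}(K^*)$. By \eqref{iso}, these restrictions span $K^*_z$ for $z\in U$. Lemma~\ref{le_pos}(b) now shows that every subsheaf of $K$ of rank $j$ has $c_1\le-jI$. For a subsheaf $0\neq\cS\subset E'$, we combine this with \eqref{adm} for $E$ and obtain
\[
c_1(\cS)=c_1(\cS\cap K)+c_1(\psi(\cS))\le-(\rk\cS-1)I.
\]

\smallskip
\noindent{\bf Step 5} (conclusion). If $k>0$, then $E'$ has larger rank than $E$, and (i) holds. Let $k=0$. Then $\det\psi$ is a non-zero section over $T$ of a line bundle with class $c_1(E)-c_1(E')$. If it has zeros, this class is that of a non-zero effective divisor. It then has positive trace, and again (i) holds. Otherwise $\psi$ is an isomorphism, and $v=u_\eta\circ\psi^{-1}$ satisfies $\dbar v=\eta$. When $\Sigma=\emptyset$, Lemma~\ref{le_transfer} gives \eqref{vbound}.
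\end{proof}

\subsection{Proof of Theorem~\ref{th_uniq}}
\noindent{\bf Step 1} (a linear relation). Consider the Fock space of entire functions $G$ with $\int|G|_1^2<\infty$. The functions $\tau_{1,\gamma}1$ are its normalized reproducing kernels at the points of $\Delta$. We claim that
\begin{equation}\label{relation}
\sum_{\gamma\in\Delta}c_\gamma\,\tau_{1,\gamma}1=0\qquad\text{for some }0\ne c\in\ell^2(\Delta).
\end{equation}
Otherwise the bounded operator $c\mapsto\sum c_\gamma\tau_{1,\gamma}1$ is injective. It intertwines the twisted shifts on $\ell^2(\Delta)$ with the operators $\tau_{1,\gamma}$, and so does the isometry in its polar decomposition. The closure of its range therefore has an orthonormal basis of the form $\{\tau_{1,\gamma}G\}_{\gamma\in\Delta}$. The function $F$ lies in the Fock space and is orthogonal to this range. Normalize it to have norm $1$. Bessel's inequality for the reproducing kernel at $z$ gives
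\[
|F(z)|_1^2+\sum_{\gamma\in\Delta}|G(z-\gamma)|_1^2\le1.
\]
Integrating over $Q$, which has volume $1$, we get $\int_Q|F|_1^2\le0$. This is a contradiction.

\smallskip
\noindent{\bf Step 2} (the trivial bundle is not maximal). Put
\[
\beta_0=\frac{\bar z_1\,d\bar z_2-\bar z_2\,d\bar z_1}{|z|^4},\qquad
\beta=(1+\pi|z|^2)e^{-\pi|z|^2}\beta_0,\qquad
\eta=\sum_{\gamma\in\Delta}\bar c_\gamma\,\tau_{-1,\gamma}\beta.
\]
By \eqref{cocycle}, $|\eta|_{-1}\lesssim w_\Delta$. Off the origin we have $\dbar\beta_0=0$ and $\dbar\beta=-\pi^2e^{-\pi|z|^2}d\bar z_1\wedge d\bar z_2$. Moreover,
\[
\tau_{-1,\gamma}\big(e^{-\pi|z|^2}\big)=e^{-\pi|z|^2}\,\overline{\tau_{1,\gamma}1}.
\]
So \eqref{relation} implies $\dbar\eta=0$ off $\Delta$, and $\eta\in\cC(\cO,\Delta)$.

Choose $\gamma$ with $c_\gamma\ne0$. Near $\gamma$ we have $\eta=\bar c_\gamma e^{-\pi|\gamma|^2/2}\beta_0(z-\gamma)+O(|z-\gamma|^{-2})$. The Bochner--Martinelli form $\beta_0\wedge dz_1\wedge dz_2$ has the same non-zero integral over all spheres centered at $0$. Hence $\eta\wedge dz_1\wedge dz_2$ has non-zero integral over small spheres centered at $\gamma$. By Stokes's theorem, $\eta$ is not $\dbar$-exact on $\Cc^2\setminus\Delta$. Since $F\in\cW(\cO,\Delta)$, Proposition~\ref{pr_enlarge} provides an admissible bundle of size larger than $(1,0)$.

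From now on let $E$ be an admissible bundle of maximal size, $r=\rk E$ and $H=-c_1(E)$. By what we have just shown and \eqref{squeeze}, we have $H\ne0$ and $0\le H\le r\alpha I$. It remains to compute $\det H$.

\smallskip
\noindent{\bf Step 3} (a positive index). Let $\eta\in\mathcal H^1_{-1}(E^*)$. By \eqref{cocycle} and the interior elliptic estimate near $Q$, the sequence $(\sup_{\gamma+Q}|\eta|_{-1})_\gamma$ lies in $\ell^2(\Delta)$. In particular $\eta\in\cC(E,\emptyset)$. Since $E$ has maximal size, Proposition~\ref{pr_enlarge} gives $\eta=\dbar v$ with the bound \eqref{vbound}. By Young's convolution inequality, $|v|_{-1}\in L^2$. Let $\chi$ be a test function equal to $1$ near $0$. The forms $\dbar(\chi(\cdot/R)v)$ are orthogonal to the harmonic form $\eta$, and they converge to $\eta$ in $L^2$ as $R\to\infty$. So $\eta=0$, and $h^1_{-1}(E^*)=0$.

The Hodge star identifies $\mathcal H^2_{-1}(E^*)$ with the conjugate of $\mathcal H^0_1(E)$. The latter space contains $\cF_\alpha(E)\ne0$. Hence $h^2_{-1}(E^*)>0$, and Proposition~\ref{pr_index} yields
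\begin{equation}\label{indexpos}
r-\tr H+\ch_2(E)>0.
\end{equation}
By \eqref{squeeze}, $\tr H\ge2(r-1)$. Since $\ch_2(E)$ is an integer, we conclude that
\begin{equation}\label{chlow}
\ch_2(E)\ge r-1.
\end{equation}

\smallskip
\noindent{\bf Step 4} (stability). Let $E_1,\dots,E_N$ be the stable quotients in (F3). Put $r_i=\rk E_i$ and $H_i=-c_1(E_i)$. The slope of $E_1$ is at most $0$, by \eqref{adm}. The slope of $E_N$ is at least $-2\alpha$, by Lemma~\ref{le_pos}(a). So $0\le\tr H_i\le2\alpha r_i$ for all $i$, and Bogomolov's inequality gives
\[
r_i\ch_2(E_i)\le\det H_i\le(\tr H_i/2)^2<r_i^2.
\]
Thus $\ch_2(E_i)\le r_i-1$, and summing gives $\ch_2(E)\le r-N$. By \eqref{chlow}, we must have $N=1$ and $\ch_2(E)=r-1$. Now \eqref{indexpos} reads $\tr H<2r-1$, so
\[
r(r-1)\le\det H\le(\tr H/2)^2<r(r-1)+\tfrac14.
\]
The number $\det H$ is an integer, being the Pfaffian of an integral alternating form. Hence $\det H=r(r-1)$.\qed

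\section{Non-uniqueness along lattices}\label{sec_non}
We now prove the converse of Theorem~\ref{th_uniq}. For $r\ge2$ the argument combines a Chern class obstruction, as in \cite{dlt}, with a computation of greatest common divisors that also appears in \cite[Lemma 2.2]{ito}.

\begin{proposition}\label{pr_non}
Let $H\ge0$ be non-zero and integral on the lattice $\Delta$. Suppose that $|\Delta|\det H=r(r-1)$ for an integer $r\ge1$. Then some entire function $F\ne0$ with $|F(z)|\lesssim e^{\pi\langle Hz,z\rangle/(2r)}$ vanishes on $\Delta$.
\end{proposition}
\begin{proof}
If $r=1$, then $\langle Hz,w\rangle=\ell(z)\overline{\ell(w)}$ for a linear form $\ell\ne0$. The group $\ell(\Delta)$ spans $\Cc$ over $\R$, and any two of its elements span a parallelogram of integer area. So it is a lattice of volume at least $1$. Its modified Weierstrass function $\sigma$ vanishes on it and satisfies $|\sigma(\zeta)|\lesssim e^{\pi|\zeta|^2/2}$. Take $F=\sigma\circ\ell$.

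Let $r\ge2$, so that $H>0$. Choose a symplectic basis $\lambda_1,\mu_1,\lambda_2,\mu_2$ of $\Delta$ for the form $\im\langle H\cdot,\cdot\rangle$. The positive integers $e_j=\im\langle H\lambda_j,\mu_j\rangle$ satisfy $e_1e_2=r(r-1)$. Put $t_j=\gcd(r,e_j)$. Every prime factor of $r$ has the same multiplicity in $e_1e_2$ as in $r$, so $t_1t_2=r$. The vectors $(r/t_j)\lambda_j$ and $\mu_j$ therefore span a sublattice $\Delta'$ of index $r$, and $H/r$ is integral on $\Delta'$.

By (F1), there is a line bundle $M$ on $T'=\Cc^2/\Delta'$ with $c_1(M)=H/r$. It satisfies $\dim H^0(T',M)=r-1$ and $c_1(M)^2=2(r-1)$. Let $G$ be the direct sum of the $r$ translates of $M$ by the elements of $\Delta/\Delta'$. Then $c_2(G)=\binom r2c_1(M)^2\ne0$. Consider the bundle map
\[
H^0(T',M)\otimes\cO\to G,\qquad\vartheta\mapsto\big(\vartheta(\cdot+\gamma)\big)_{\gamma\in\Delta/\Delta'}.
\]
If it were injective on every fibre, its cokernel would be a line bundle, and $c_2(G)$ would vanish. So some $\vartheta\ne0$ vanishes on a coset $z_0+\Delta$. By (F1), $\vartheta$ is an entire function with $|\vartheta(z)|\lesssim e^{\pi\langle Hz,z\rangle/(2r)}$. Take $F(z)=\vartheta(z+z_0)e^{-\pi\langle Hz,z_0\rangle/r}$.
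\end{proof}

\section{Proof of Theorems~\ref{th_gabor} and~\ref{th_lat}}\label{sec_main}
\begin{proof}[Proof of Theorem~\ref{th_gabor}]
The necessity follows from Proposition~\ref{pr_known}(c),(d) and Proposition~\ref{pr_non}.

Conversely, suppose that $\alpha:=|\Delta|^{1/2}<1$ and that $\cG(g_\pi,\Delta)$ is not a frame. Let $F$ be the function provided by Proposition~\ref{pr_known}(c). Theorem~\ref{th_uniq} applies to $F(\sqrt\alpha\,z)$ and the lattice $\Delta/\sqrt\alpha$, which has volume $1$. It gives an integer $r$ and a matrix $H'$. Then $H=H'/\alpha$ is non-zero, is integral on $\Delta$, and satisfies \eqref{obstr}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co_trans}]
Suppose that $H\ge0$ is non-zero and integral on $\Delta$. Then $H\Delta\subset\Delta^\circ$, so $H$ induces a holomorphic homomorphism $\Cc^2/\Delta\to\Cc^2/\Delta^\circ$. If $H$ has rank one, the image is a compact curve. If $H>0$, the homomorphism is an isogeny, and it maps the zero set of a theta function to a compact curve. So no such $H$ exists for a transcendental lattice, and Theorem~\ref{th_gabor} applies.
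\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_lat}]
Put $b=\sqrt{a/\pi}$ and $\Delta=b\La+ib^{-1}\Z^2$, so that $|\Delta|=|\La|$. Write a Hermitian matrix as
\[
H=S+it\begin{bmatrix}0&-1\\1&0\end{bmatrix},
\]
with $S$ real symmetric and $t\in\R$. Testing on the real and the imaginary vectors of $\Delta$, we find that $H$ is integral on $\Delta$ if and only if
\begin{equation}\label{intcond}
S\La\subset\Z^2,\qquad tb^2|\La|\in\Z,\qquad tb^{-2}\in\Z.
\end{equation}

\noindent{\bf Part (a)}. By Proposition~\ref{pr_known}(b) and a dilation, all translates of $\La$ are sampling sets if and only if $\cG(g_\pi,\Delta)$ is a frame. Let $|\La|<1$, and let $H$ be integral on $\Delta$ and satisfy \eqref{obstr}. The eigenvalues of $|\La|^{1/2}H$ lie in $[0,r]$ and have product $r(r-1)$, so they lie in $[r-1,r]$. Their difference is at least $2|t|\,|\La|^{1/2}$. Hence $t^2|\La|\le1/4$. By \eqref{intcond} this number is an integer, so $t=0$.

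The matrices excluded in Theorem~\ref{th_gabor} therefore correspond exactly to the Pell pairs with $\|S\|\le r$. So the criterion of that theorem is $\rho(\La)>1$.

\smallskip
\noindent{\bf Part (b)}. If $|\La|>1$, the claim follows from the necessary condition $D^-\ge1$; see \cite[Section 2]{ruz}. Otherwise there is a Pell pair with $\|S\|<r$. Let $F$ be given by Proposition~\ref{pr_non} with $H=S$. For $x_0,\xi\in\R^2$ put
\[
G(z)=F\big(b(z-x_0)\big)\,e^{\xi\cdot z+a\,z\cdot z/2},\qquad
\Psi(z)=\sum_{m\in\Z^2}G(z+i\pi m/a).
\]
For some $\varepsilon>0$ we have $|G(z)|\lesssim e^{a|\re z|^2-\varepsilon|z|^2}$. So $\Psi$ is entire, it vanishes on $x_0+\La$, and $|\Psi(z)|\lesssim e^{(a-\varepsilon)|\re z|^2}$. At a point $z$ with $F(b(z-x_0))\ne0$, the quantity $e^{-\xi\cdot z}\Psi(z)$ is a Fourier series in $\xi$ with a non-zero coefficient. We can therefore fix $\xi$ so that $\Psi\ne0$.

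By periodicity, $\Psi(z)=\sum_m\beta_me^{2a\,m\cdot z}$. Computing $\beta_m$ on $\re z=m$ gives $|\beta_m|\lesssim e^{-(a+\varepsilon)|m|^2}$. Hence
\[
e^{-a|x|^2}\Psi(x)=\sum_{m\in\Z^2}\beta_me^{a|m|^2}g_a(x-m)
\]
is a non-zero element of $V^1_a(\R^2)$ that vanishes on $x_0+\La$.
\end{proof}

For slanted configurations we use the coordinates $j=m\cdot(p,q)$ and $k=m\cdot(-q,p)$ of a point $m\in\Z^2$. The pairs $(j,k)$ form a subgroup $\mathcal L\subset\Z^2$ of index $n$. It contains $n\Z^2$, and it projects onto each factor because $\gcd(p,q)=1$. Hence there is an integer $\kappa$, coprime to $n$, such that
\begin{equation}\label{L}
\mathcal L=\{(j,k)\in\Z^2:k\equiv\kappa j\pmod n\}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{co_slant}]
We have $|\La|=n/(d_1d_2)$. Use the orthonormal basis $(p,q)/\sqrt n$, $(-q,p)/\sqrt n$. In this basis, the matrices with $S\La\subset\Z^2$ are
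\[
S=\frac1n\begin{bmatrix}d_1j_1&d_2j_2\\ d_1k_1&d_2k_2\end{bmatrix},\qquad(j_1,k_1),(j_2,k_2)\in\mathcal L.
\]
The diagonal ones are $\operatorname{diag}(kd_1,ld_2)$ with $k,l\in\Z$. So the solutions of \eqref{stair} correspond to the diagonal Pell pairs with $\|S\|\le r$. If $d_1/d_2\notin\Q$, every symmetric $S$ of this form is diagonal. Parts (a) and (b) now follow from Theorem~\ref{th_lat}.

In part (c) we have $n=37$. The points $m=(2,0)$ and $m=(-1,3)$ give $(j_1,k_1)=(12,-2)$ and $(j_2,k_2)=(-3,19)$. Then
\[
S=\frac{2.55}{37}\begin{bmatrix}36&-6\\-6&38\end{bmatrix},\qquad|\La|\det S=6,\qquad\|S\|=2.55\,(1+37^{-1/2})<3.
\]
So $(3,S)$ is a Pell pair, $\rho(\La)<1$, and no translate of $\La$ is a sampling set.

Now choose an irrational $d_1'\in(7.6,7.65)$. For the densities $(d_1',d_2)$, the system \eqref{stair} has no solution with $r=1$. A solution with $r\ge2$ would have $37\mid r(r-1)$, and so $r\ge37$. It would follow that $d_1'd_2\le37r/(r-1)\le37^2/36$, whereas $d_1'd_2>38.7$. By part (b), all translates of $\La(\Z/d_1',\Z/d_2)$ are sampling sets. This remains true when we enlarge $\Z/d_1'$ to a separated set of density $7.65$.
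\end{proof}

\section{Proof of Theorem~\ref{th_nonuni}}\label{sec_nonuni}
Put $\varphi(x)=e^{-anx^2}$. For a bounded sequence $c$ define the entire functions
\[
h_c(z)=\sum_{j\in\Z}c_j\,\varphi(z-j/n),\qquad
\Psi_c(z)=e^{anz^2}h_c(z)=\sum_{j\in\Z}c_je^{-aj^2/n}e^{2ajz}.
\]
The function $\Psi_c$ has period $i\pi/a$, and $|\Psi_c(z)|\lesssim e^{an(\re z)^2}$. If $c\ne0$, Jensen's formula for an annulus in the variable $e^{2az}$ gives
\begin{equation}\label{jensen}
\sum_{\Psi_c(z)=0,\ 0\le\im z<\pi/a}(R-|\re z|)_+\le nR^2+O(1),\qquad R\to\infty.
\end{equation}
Zeros are always counted with multiplicity. If $c$ is supported on a single residue class $\nu+n\Z$, then
\begin{equation}\label{rot}
\Psi_c\big(z+\tfrac{i\pi l}{an}\big)=e^{2\pi il\nu/n}\,\Psi_c(z),\qquad l\in\Z.
\end{equation}
The following analogue of Descartes's rule of signs is proved in Section~\ref{sec_post}.

\begin{lemma}\label{le_desc}
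Let $J\subset\Z$ be a union of $m$ residue classes modulo $n$. Let $X\subset\R$ be separated, with $D^-(X)>m$.
\begin{itemize}
\item[(a)] If $c\in\ell^\infty(J)$ and $h_c$ vanishes on $X$, then $c=0$.
\item[(b)] For each $j_0\in J$ there is $\mu\in\ell^1(X)$ such that the summable sequence $\hat\mu_j=\sum_{x\in X}\mu_x\varphi(x-j/n)$, $j\in\Z$, satisfies $\hat\mu_j=\delta_{j,j_0}$ for $j\in J$.
\end{itemize}
\end{lemma}

We turn to the theorem.

\smallskip
\noindent{\bf Part (a)}. A weak limit of translates of $\La(X,Y)$ is again a configuration \eqref{slanted}, with densities at least $d_1$ and $d_2$. By Proposition~\ref{pr_known}(a), it suffices to show that a function $f\in V^\infty_a(\R^2)$ that vanishes on $\La(X,Y)$ is zero. Index the coefficients of $f$ by the group \eqref{L}, and set $c_{j,k}=0$ for $(j,k)\notin\mathcal L$. The hypothesis becomes
\begin{equation}\label{vanish}
\sum_{j\in\Z}f_j(y)\,\varphi(x-j/n)=0\quad(x\in X,\ y\in Y),\qquad f_j(y):=\sum_{k\in\Z}c_{j,k}\,\varphi(y-k/n).
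\end{equation}
The coefficients of $f_j$ are supported on the class $\kappa j+n\Z$. Fix $j_0\in\Z$. We show that $c_{j_0,k}=0$ for all $k$.

Suppose first that \eqref{cond1} holds. Here the argument is modeled on Kruskal's rank condition for tensors \cite{kr}. Choose a union $J$ of $m$ classes that contains $j_0$, and take $\mu$ from Lemma~\ref{le_desc}(b). Summing \eqref{vanish} against $\mu$, we see that $h_{c'}$ vanishes on $Y$, where $c'_k=\sum_j\hat\mu_jc_{j,k}$. The sequence $c'$ is bounded and is supported on at most $n+1-m$ classes. By Lemma~\ref{le_desc}(a), $c'=0$. For $k\equiv\kappa j_0$ we have $c'_k=c_{j_0,k}$, which proves the claim.

Now suppose that \eqref{cond2} holds. The roles of $j$ and $k$ in \eqref{L} are symmetric, so we may assume that $d_1>n-1$ and $d_2>n/(n-1)$. For each residue $\nu\not\equiv j_0$, apply Lemma~\ref{le_desc}(b) with $J=\Z\setminus(\nu+n\Z)$. Then \eqref{vanish} gives
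\[
f_{j_0}(y)=-\sum_{j\equiv\nu}\hat\mu_jf_j(y),\qquad y\in Y.
\]
So for each of the $n$ residues $\nu$ there is a bounded sequence $c^{(\nu)}$, supported on $\kappa\nu+n\Z$, such that $h_{c^{(\nu)}}=f_{j_0}$ on $Y$. For $\nu\equiv j_0$ we take $c^{(\nu)}_k=c_{j_0,k}$. Let $c'=\sum_\nu c^{(\nu)}$. By \eqref{rot}, for $y\in Y$ and $l=1,\dots,n-1$,
\[
\Psi_{c'}\big(y+\tfrac{i\pi l}{an}\big)=e^{any^2}f_{j_0}(y)\sum_{\nu\bmod n}e^{2\pi il\kappa\nu/n}=0.
\]
These zeros contribute at least $(n-1)d_2R^2-o(R^2)$ to the sum in \eqref{jensen}. Since $(n-1)d_2>n$, we must have $c'=0$. The sequences $c^{(\nu)}$ have disjoint supports, so $c_{j_0,k}=0$ for all $k$.

\smallskip
\noindent{\bf Part (b)}. By symmetry we may assume that $d_2\le d_1$. We exhibit a solution $(k,l,r)$ of \eqref{stair}.
\begin{itemize}
\item If $d_2\le1$, take $(0,1,1)$.
\item If $1<d_2\le\frac n{n-1}$, then $d_1\le n$, because \eqref{cond1} fails. Take $(1,n-1,n)$.
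\item If $d_2>\frac n{n-1}$, then $d_1\le n-1$, because \eqref{cond2} fails. Since $(n-2)d_2\le n-1$, we can take $\big(n-1,(n-1)(n-2),(n-1)^2\big)$.
\end{itemize}
By Corollary~\ref{co_slant}(a), some translate of $\La(d_1^{-1}\Z,d_2^{-1}\Z)$ is not a sampling set. This translate has the required form.\qed

\section{Postponed proofs}\label{sec_post}
\begin{proof}[Proof of Lemma~\ref{le_dbar}]
The difference of two solutions is entire, and it tends to zero outside small balls around the points of $\Sigma$. It vanishes by the maximum principle.

For the existence, write $\theta=\theta_1d\bar z_1+\theta_2d\bar z_2$ and put $B_j(z)=\bar z_j/(\pi^2|z|^4)$. These functions are harmonic off the origin, and $\sum_j\partial B_j/\partial\bar z_j=\delta_0$. Since $\theta$ is integrable and closed, the function $u=\sum_jB_j*\theta_j$ solves $\dbar u=\theta$. It is continuous off $\Sigma$.

Let $\chi$ be a radial mollifier supported in $\{|z|\le\delta/2\}$. The function $u'=u*\chi$ is smooth and tends to zero at infinity, and $|\dbar u'|=|\theta*\chi|\lesssim e^{-\varepsilon|z|^2}$. Given $z$, choose a unit vector $e$ with $\langle z,e\rangle=0$. The Cauchy--Pompeiu formula on the line $z+\Cc e$ gives
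\[
|u'(z)|\lesssim\int_\Cc\frac{e^{-\varepsilon(|z|^2+|\zeta|^2)}}{|\zeta|}\,dA(\zeta)\lesssim e^{-\varepsilon|z|^2}.
\]
Finally, $u-u'=\sum_j(B_j-B_j*\chi)*\theta_j$. By the mean value property, $B_j-B_j*\chi$ is an integrable function supported in $\{|z|\le\delta/2\}$. Hence $|u(z)-u'(z)|\lesssim e^{-\varepsilon|z|^2}$ whenever $\dist(z,\Sigma)\ge\delta$. All constants depend only on $\Sigma$, $\varepsilon$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le_desc}]
\noindent{\bf Part (a)}. Taking real and imaginary parts, we may assume that $c$ is real. Let $\nu_h(x)$ be the number of zeros of $h$ in $[-x,x]$, and put $N_h(R)=\int_0^R\nu_h(x)\,dx$. It suffices to prove that
\begin{equation}\label{count}
N_h(R)\le mR^2+O(R)
\end{equation}
whenever $h=h_c$ and the support of $c$ meets exactly $m\ge1$ classes. We use induction on $m$. If $m=1$, then by \eqref{rot} each real zero produces $n$ zeros in \eqref{jensen}, and \eqref{count} follows.

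Let $m\ge2$ and choose $j_1$ with $c_{j_1}\ne0$. For $0<t\le1$ put $y_t=\pi t/(2an)$ and
\[
h^t(z)=\sum_jc_j\sin\big(\pi t(j-j_1)/n\big)\,\varphi(z-j/n).
\]
For real $x$,
\begin{equation}\label{ht}
h^t(x)=e^{-any_t^2}\im\big(e^{i\pi t(x-j_1/n)}h(x+iy_t)\big).
\end{equation}
For all but countably many $t$, the function $h$ has no zeros on the line $\im z=y_t$. Fix such a $t$. Let $A(x)$ be a continuous branch of $\arg h(x+iy_t)$, and put
\[
L(x)=\int_{-y_t}^{y_t}\log|h(x+iy)|\,dy.
\]
The function $L$ is locally absolutely continuous. Apply the argument principle to the rectangle $[-x,x]\times[-y_t,y_t]$, and use $h(\bar z)=\overline{h(z)}$. For almost every $x>0$ this gives
\[
2\pi\nu_h(x)\le2\big(A(-x)-A(x)\big)+L'(x)-L'(-x).
\]
By \eqref{ht}, $h^t$ vanishes wherever $A(x)+\pi t(x-j_1/n)\in\pi\Z$. Therefore
\[
\nu_{h^t}(x)\ge\tfrac1\pi\big(A(-x)-A(x)\big)-2tx-1.
\]
We combine the two inequalities and integrate:
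\[
N_h(R)\le N_{h^t}(R)+R^2+R+\tfrac1{2\pi}\big(L(R)+L(-R)-2L(0)\big).
\]
The last term is bounded above uniformly in $R$ and $t$, because $h$ is bounded on horizontal strips and $\log|h(iy)|$ is locally integrable. As $t\to1$, the functions $h^t$ converge locally uniformly to $h^1$. The coefficients of $h^1$ meet exactly $m-1$ classes; in particular $h^1\neq0$. By Hurwitz's theorem, $\limsup_{t\to1}N_{h^t}(R)\le N_{h^1}(R)$. Now \eqref{count} follows from the induction hypothesis.

\smallskip
\noindent{\bf Part (b)}. We use Beurling's compactness argument to show that the operator $\ell^\infty(J)\to\ell^\infty(X)$, $c\mapsto h_c|_X$, is bounded below. If it is not, there are sequences of norm $1$ whose images tend to zero. Translating the functions and the set $X$ by integers preserves $J$. So we may assume that each sequence has an entry of modulus at least $1/2$ with index in $[0,n)$. Passing to a subsequence, we obtain $0\ne c\in\ell^\infty(J)$ such that $h_c$ vanishes on a weak limit $X'$ of translates of $X$. Since $D^-(X')\ge D^-(X)>m$, this contradicts part (a).

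The operator is the adjoint of $\ell^1(X)\to\ell^1(J)$, $\mu\mapsto\hat\mu|_J$. By the closed range theorem, the latter map is surjective.
\end{proof}

\end{document}
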